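\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\newcommand{\crys}{{\mathrm{crys}}}
\newcommand{\dR}{{\mathrm{dR}}}
\newcommand{\Fr}{{\mathrm{Fr}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
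\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\OC}{\mathcal{O}\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\tX}{\widetilde{X}}

\title{Weakly admissible $F$-isocrystals on projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a version of the Colmez--Fontaine theorem over a smooth projective base. If the base is unramified and the rank is less than $p$, a filtered $F$-isocrystal of arbitrary weights comes from a crystalline $\ZZ_p$-local system if and only if it is weakly admissible and its connection has a lattice whose Higgs reduction is semistable. For $F$-isocrystals built from Gauss--Manin connections of good reduction, we give a criterion with no restriction on the rank or the ramification. We also show that weak admissibility at every point, even together with stability of the Higgs bundle, does not suffice in general.
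\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The admissibility problem}
Let $K$ be a finite extension of $\QQ_p$ with residue field $k$. Let $X$ be a smooth projective $\cO_K$-scheme of relative dimension $d$ with geometrically connected fibers. A \emph{filtered $F$-isocrystal} $D=(\cE,\Fil)$ on $X$ is a convergent $F$-isocrystal $\cE$ on $X_k$, together with a Griffiths transverse filtration by subbundles of the associated connection $(V,\nabla)$ on $X_K$. Every crystalline $\ZZ_p$-local system on $X_K$ gives such an object, and we call the objects obtained in this way \emph{admissible}. The main example is the Gauss--Manin connection of a family with analytically good reduction. Its $F$-isocrystal was conjectured to exist by Ogus \cite{Ogu84} and constructed by Guo \cite{Guo26}.

Crystalline local systems are now easy to recognize on the \'etale side, by the pointwise criterion of Guo--Yang \cite{GY24} and by purity \cite{Guo26}. The relative $p$-adic monodromy problem is treated in \cite{DMY26,Du26}. This article addresses the other half of Fontaine's program: \emph{which filtered $F$-isocrystals are admissible?} For $d=0$ the answer is the theorem of Colmez--Fontaine \cite{CF00}, whose condition makes sense for every $d$.

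\begin{definition}
For a sub-$F$-isocrystal $\cE'\subset\cE$ with connection $V'\subset V$, let $t_N(\cE')$ be the slope of $\det\cE'$, and put $t_H(\cE')=\sum_i i\rk\gr^iV'$ for the induced filtration. We call $D$ \emph{weakly admissible} if $t_H(\cE')\le t_N(\cE')$ for all $\cE'$, with equality for $\cE'=\cE$.
\end{definition}

Passing to the fiber at a classical point $x$ preserves $t_N(\cE')$ and can only increase $t_H(\cE')$. So $D$ is weakly admissible as soon as one fiber $D_x$ is. In particular, admissible objects are weakly admissible.

The converse fails for $d>0$, even if all fibers are weakly admissible. The constant isocrystal of slope $1/2$ on $\mathbb{P}^1$, filtered by the tautological line, is a counterexample (compare \cite{GH94}), and Moon \cite{Moo18} gives a local one. The known positive results take a different form. Faltings \cite{Fal89} starts from a lattice compatible with both the filtration and Frobenius. Kedlaya--Liu \cite{KL15} produce a $\QQ_p$-local system on an open subset, which need not have a lattice.

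\subsection{A criterion over an unramified base}
In the example on $\mathbb{P}^1$, the Higgs bundle $(\gr V,\theta=\gr\nabla)$ is unstable. The missing condition turns out to be semistability modulo $p$. Fix a relatively ample class $H$ on $X$. For a coherent sheaf $\cF$ on $X_k$, put
\[
c(\cF)=\bigl(\ch_1(\cF)H^{d-1},\ \ch_2(\cF)H^{d-2},\ \dots,\ \ch_d(\cF)\bigr)\in\QQ^d,
\]
and order $\QQ^d$ lexicographically. We call a Higgs sheaf $\cF$ \emph{semistable} if $c(\cF)=0$ and $c(\cG)\le0$ for every Higgs subsheaf $\cG$. On a curve this is the usual semistability in degree zero. In general it is a variant of Gieseker semistability.

\begin{definition}
Assume that $\cO_K=W(k)$. A \emph{lattice} in $V$ is a $\nabla$-stable coherent $\cO_X$-submodule $M\subset V$ with $M[1/p]=V$. We filter it by $M^i=M\cap\Fil^iV$. It is \emph{Higgs-semistable} if the Higgs sheaf $(\gr M)/p$ is semistable.
\end{definition}

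This condition does not involve the Frobenius structure.

\begin{maintheorem}\label{A}
Assume that $p>2$ and $\cO_K=W(k)$. Let $D$ be a filtered $F$-isocrystal on $X$ that satisfies one of the following:
\begin{enumerate}[label=\upshape{(\alph*)}]
\item the jumps of the filtration lie in an interval of length $p-2$;
\item every irreducible subquotient of $(V,\nabla)$ has rank less than $p$.
\end{enumerate}
Then $D$ is admissible if and only if it is weakly admissible and has a Higgs-semistable lattice.
\end{maintheorem}

In case (b) the Hodge--Tate weights are arbitrary. Since semistability spreads out, we get a converse to Ogus's conjecture at large primes: a weakly admissible Frobenius structure on a global connection comes from a crystalline local system.

\begin{maincorollary}\label{B}
Let $Y$ be a smooth projective geometrically connected variety over a number field. Let $(V,\nabla)$ be an integrable connection on $Y$, with a Griffiths transverse filtration by subbundles such that $\gr V$ is a slope semistable Higgs bundle. At all but finitely many finite places, every weakly admissible Frobenius structure on $(V,\nabla,\Fil)$ is admissible.
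\end{maincorollary}

Every integrable connection has such a filtration (Theorem \ref{Simpson}). If the connection is absolutely irreducible, weak admissibility only prescribes the slope of the determinant.

Case (a) of Theorem \ref{A} follows the strategy of Laffaille \cite{Laf80} for $d=0$: we look for a fixed point of the operator $M\mapsto\sum_ip^{-i}\varphi(M^i)$. Modulo $p$ this operator is the Higgs--de Rham flow of Lan--Sheng--Zuo \cite{LSZ19}. Esnault--Groechenig \cite{EG20} used rigidity to make that flow periodic. We instead compare lattices in the manner of Langton \cite{Lgt75}. This shows that the operator preserves the set of Higgs-semistable lattices, which behaves like the set of lattices in a single vector space.

\subsection{Arbitrary ramification and rank}
Case (b) uses a second theorem, which holds for every $K$ and every $p$.

\begin{definition}
An $F$-isocrystal on $X_k$ is \emph{of \'etale origin} with respect to $X$ if every irreducible subquotient of its underlying isocrystal is a subquotient of the isocrystal underlying some admissible object on $X$.
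\end{definition}

This condition involves neither the filtration nor the choice of Frobenius structure. By \cite{Guo26}, it holds for Ogus's $F$-isocrystals. Hence it holds for all $F$-isocrystals obtained from these and from constant ones by tensor products, subquotients and extensions.

\begin{maintheorem}\label{C}
Let $D=(\cE,\Fil)$ be a filtered $F$-isocrystal on $X$ with $\cE$ of \'etale origin. Then $D$ is admissible if and only if it is weakly admissible and $\gr V$ is a slope semistable Higgs bundle on $X_K$.
\end{maintheorem}

The proof shows that the period sheaves of $D$ become constant on the universal pro-finite-\'etale cover, and then applies the Colmez--Fontaine theorem to one fiber. The closest earlier results are the comparison theorems for fundamental groups of Olsson \cite{Ols11} and Andreatta--Iovita--Kim \cite{AIK15}. The use of this cover is borrowed from the $p$-adic Simpson correspondence \cite{Fal05,Heu24}.

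\subsection{A counterexample}
One might hope to drop the hypothesis on $\cE$ from Theorem \ref{C}, or the lattice from Theorem \ref{A}. Neither is possible.

\begin{maintheorem}\label{D}
For every $p>2$ there are a finite field $k$, a smooth projective curve $X$ over $W(k)$, and a filtered $F$-isocrystal $D$ on $X$ of rank two and weights $0,1$, such that every classical fiber of $D$ is weakly admissible, the Higgs bundle $\gr V$ is stable, and $D$ is not admissible.
\end{maintheorem}

For rank two objects of this kind, Theorem \ref{A} says that admissibility is equivalent to an Eichler--Deuring mass formula (Proposition \ref{mass}). We break that formula by regluing a Shimura curve around a supersingular point. The construction uses the deformation theory behind \cite{Moc96}, and is analogous to the bubbling of complex projective structures \cite{GKM00}.

\begin{remark}
These results do not settle the admissibility problem in full. Outside the hypotheses of Theorem \ref{A}, Theorem \ref{C} reduces it to deciding which irreducible $F$-isocrystals are of \'etale origin, and we have no intrinsic criterion for that.
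\end{remark}

\subsection{Convention}
We keep $K$, $k$, $X$ and $H$ as above. Isocrystals are convergent and have coefficients in $W(k)[1/p]$, and connections are integrable. Frobenius pullback is an autoequivalence of the category of isocrystals \cite{Ogu84}. If $K$ is unramified, isocrystals form a full subcategory of connections on $X_K$, stable under subquotients. We identify algebraic, formal and rigid coherent sheaves by GAGA. We write $\Fr$ for the absolute Frobenius of $X_k$, and $C$ for the completed algebraic closure of $K$. A crystalline local system always has a $\ZZ_p$-lattice.

\section{Strongly divisible lattices}\label{sec:lattices}
This section proves Theorem \ref{A} in case (a). We assume that $p>2$ and $\cO_K=W=W(k)$. Because we pass to subquotients, we allow filtrations by arbitrary coherent subsheaves in this section.

\subsection{Semistable lattices}
Let $\xi$ be the generic point of $X_k$. By d\'evissage, $c$ extends to an additive function on coherent $\cO_X$-modules killed by a power of $p$. It is positive on every nonzero module whose stalk at $\xi$ vanishes. We call such a torsion module, equipped with a connection or a Higgs field, \emph{semistable} if $c$ vanishes on it and is $\le0$ on all invariant submodules.

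\begin{lemma}\label{abelian}
\begin{enumerate}[label=\upshape{(\roman*)}]
\item Extensions of semistable modules are semistable. If an invariant submodule of a semistable module has $c=0$, then it and the quotient are semistable.
\item The kernel, image and cokernel of a map of semistable modules are semistable.
\item A semistable module with zero stalk at $\xi$ is zero. Hence descending chains of semistable modules stabilize.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from additivity. In (ii), the image has $c\ge0$ as a quotient and $c\le0$ as a submodule, so (i) applies. Part (iii) follows from the positivity noted above, and from the finite length of the stalk at $\xi$.
\end{proof}

Let $(V,\nabla,\Fil)$ be a filtered connection on $X_K$ and $M$ a lattice. The Chern classes of $V$ are numerically trivial, so $c(M/p)=0$. The module $\gr M$ has no $p$-torsion, so the $M^i/p$ form a filtration of $M/p$ with graded sheaf $(\gr M)/p$. We call $M$ \emph{$\nabla$-semistable} if the connection $M/p$ is semistable.

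\begin{lemma}\label{compare}
\begin{enumerate}[label=\upshape{(\roman*)}]
\item If $M$ and $N$ are $\nabla$-semistable lattices, then $M/(M\cap N)$ is semistable, and $M\cap N$ and $M+N$ are $\nabla$-semistable.
\item A Higgs-semistable lattice is $\nabla$-semistable. If $V$ has one Higgs-semistable lattice, then all $\nabla$-semistable lattices are Higgs-semistable.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For large $a$, the module $M/(M\cap N)=(M+N)/N$ is the image of $M/p^aM\to p^{-a}N/N$, so it is semistable. Let $L\subset L'$ be any lattices with $Q=L'/L$ semistable. The exact sequence
\[
0\to Q[p]\to L/p\to L'/p\to Q/p\to0
\]
shows that $L$ is $\nabla$-semistable if and only if $L'$ is. This proves (i).

(ii) A $\nabla$-stable subsheaf $\cF\subset M/p$, with the induced filtration, gives a Higgs subsheaf $\gr\cF\subset(\gr M)/p$ with the same value of $c$. This proves the first claim.

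Now let $M$ be Higgs-semistable and $N$ be $\nabla$-semistable. After scaling, $N\subset M$. Using the chain of $\nabla$-semistable lattices $N+p^jM$, we reduce to the case $pM\subset N\subset M$. Put $\cF=N/pM$, so that $c(\cF)=0$. We have $N^i/pM^i=\cF\cap(M^i/p)$, and therefore
\[
p\gr M\subset\gr N\subset\gr M,\qquad \gr N/p\gr M=\gr\cF.
\]
By Lemma \ref{abelian}, both $\gr\cF$ and $\gr M/\gr N$ are semistable. The Higgs sheaf $(\gr N)/p$ is an extension of the first by the second.
\end{proof}

\begin{lemma}\label{extension}
Let $0\to V'\to V\to V''\to0$ be an exact sequence of connections, and give $V'$ and $V''$ the induced filtrations.
\begin{enumerate}[label=\upshape{(\roman*)}]
\item Let $M'\subset V'$ and $M''\subset V''$ be lattices. Then $M''$ is the image of a lattice $N\subset V$. For any such $N$ and all large $a$, the lattice $N_a=N+p^{-a}M'$ fits into exact sequences
\[
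0\to p^{-a}M'^{\,i}\to N_a^i\to M''^{\,i}\to0\qquad(i\in\ZZ).
\]
\item $V$ has a Higgs-semistable lattice if and only if both $V'$ and $V''$ do.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) To get $N$, intersect the preimage of $M''$ with a large lattice. For large $a$ we have $N\cap V'\subset p^{-a}M'$, which identifies the kernel. The union of the $N_a$ is the preimage of $M''$. So the images of the $N_a^i$ exhaust the coherent sheaf $M''^{\,i}$.

(ii) The sequences in (i) give an exact sequence of graded modules, which stays exact modulo $p$. So $N_a$ is Higgs-semistable if $M'$ and $M''$ are.

Conversely, let $N$ be Higgs-semistable, and put $M'=N\cap V'$ and $M''=N/M'$. Since $M'/p\subset N/p$ has $c=0$, both $M'$ and $M''$ are $\nabla$-semistable. Hence so is $N_a$, which is then Higgs-semistable by Lemma \ref{compare}. Now apply Lemma \ref{abelian}(i) to $(\gr p^{-a}M')/p\subset(\gr N_a)/p$.
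\end{proof}

\subsection{The flow}
For the rest of this section, let $D$ be a filtered $F$-isocrystal with $\Fil^0V=V$ and $\Fil^{p-1}V=0$.

\begin{construction}
Let $L\subset V$ be a $\nabla$-stable coherent $\cO_X$-submodule, not necessarily of full rank. Put $L^i=L\cap\Fil^iV$ and $\widetilde L=\sum_{i\ge0}p^{-i}L^i$. By transversality, $\widetilde L$ is stable under $p\nabla$.

On an affine formal open with \'etale coordinates $t_1,\dots,t_d$, choose a Frobenius lift $\Phi$. It is flat, and it gives a horizontal isomorphism $\varphi_\Phi\colon\Phi^*V\to V$. Put
\[
\Psi(L)=\varphi_\Phi(\Phi^*\widetilde L).
\]
This is $\nabla$-stable because $p$ divides $d\Phi$. If $\Phi'$ is another lift and $\Phi(t_j)-\Phi'(t_j)=pz_j$, then
\begin{equation}\label{Taylor}
\varphi_\Phi(1\otimes m)=\sum_I\varphi_{\Phi'}\Bigl(z^I\otimes\frac{(p\nabla)^Im}{I!}\Bigr).
\end{equation}
The operator $(p\nabla)^I/I!$ preserves $\widetilde L$ if $|I|<p$. If $|I|\ge p$ it maps $\widetilde L$ into $p\widetilde L$, since $\widetilde L\subset p^{2-p}L$ and $|I|-(p-2)-v_p(I!)\ge1$. So $\Psi(L)$ does not depend on $\Phi$, and we obtain a $\nabla$-stable coherent submodule $\Psi(L)\subset V$ on all of $X$. The operator $\Psi$ preserves inclusions and commutes with multiplication by $p$.
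\end{construction}

For lattices $M$ and $N$, let $[M:N]\in\ZZ$ be their relative length at $\xi$. We have $[\widetilde M:M]=t_H(\cE)$, and $\det\varphi_\Phi$ has valuation $t_N(\cE)$. Thus
\begin{equation}\label{index}
[\Psi(M):M]=t_H(\cE)-t_N(\cE).
\end{equation}
The connection $\Psi(M)/p$ is the inverse Cartier transform of Ogus--Vologodsky \cite{OV07} applied to $(\gr M)/p$. We recall the proof of the property we need.

\begin{lemma}\label{Cartier}
Let $M$ be a lattice. There is a bijection $\cG\mapsto\cG^\sharp$ from Higgs subsheaves of $(\gr M)/p$ to $\nabla$-stable subsheaves of $\Psi(M)/p$, and the $j$-th entry of $c(\cG^\sharp)$ is $p^j$ times that of $c(\cG)$. In particular, if $M$ is Higgs-semistable then so is $\Psi(M)$.
\end{lemma}
\begin{proof}
If $\sum_{i\ge i_0}p^{-i}m_i=0$ with $m_i\in M^i$, then $m_{i_0}\in M^{i_0+1}$. So $\widetilde M$ is the quotient of $\bigoplus_{i\ge0}M^i$ that identifies each $m\in M^{i+1}$, placed in degree $i$, with $pm$ placed in degree $i+1$. It follows that $(\widetilde M/p,p\nabla)=((\gr M)/p,\theta)$.

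Take $\Phi(t_j)=t_j^p$. Then $\Psi(M)/p$ is locally $\Fr^*((\gr M)/p)$, with connection $\partial_j+t_j^{p-1}\Fr^*\theta_j$. As $\theta_j^p=0$, its $p$-curvature is $-\Fr^*\theta_j$. So a $\nabla$-stable subsheaf is stable under each $\Fr^*\theta_j$ and each $\partial_j$. By Cartier descent it equals $\Fr^*\cG$ for a unique Higgs subsheaf $\cG$.

By \eqref{Taylor}, the transition maps modulo $p$ are $\sum_{|I|<p}z^I\Fr^*\theta^I/I!$. They preserve $\Fr^*\cG$, so the local bijections glue. They induce the identity on the graded pieces of the filtration $\Fr^*(\cG\cap\bigoplus_{i\le n}\gr^i)$. So $\cG^\sharp$ and $\Fr^*\cG$ have the same class in $K$-theory, which gives the formula for $c$.

If $M$ is Higgs-semistable, it follows that $\Psi(M)$ is $\nabla$-semistable, and Lemma \ref{compare}(ii) applies.
\end{proof}

\subsection{Fixed lattices}
A lattice with $\Psi(M)=M$ is a Fontaine--Faltings module. We use the following known results.

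\begin{theorem}[Faltings, Hokaj]\label{FH}
\begin{enumerate}[label=\upshape{(\roman*)}]
\item If $\Psi(M)=M$ for a lattice $M$, then $\gr M$ is locally free and $D$ is admissible.
\item If $D$ is admissible, then it has a lattice with $\Psi(M)=M$.
\end{enumerate}
\end{theorem}

Part (i) is \cite[Thms.\ 2.1, 2.6 and \S V]{Fal89}. For (ii), Hokaj \cite{Hok24} proves that over a $p$-completely \'etale $W\langle t_1^{\pm1},\dots,t_d^{\pm1}\rangle$-algebra, Faltings's functor is an equivalence onto crystalline $\ZZ_p$-representations with weights in $[0,p-2]$. The local lattices glue by full faithfulness. We use (ii) only for the necessity of the lattice in Theorem \ref{A}, and hence for Theorem \ref{D}. In weights $0,1$, which is all that Theorem \ref{D} needs, it also follows from \cite{LM20}.

The next statement is a Gieseker-type variant of the semistability results of \cite{OV07,LSZ19}.

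\begin{proposition}\label{necessary}
A lattice with $\Psi(M)=M$ is Higgs-semistable.
\end{proposition}
\begin{proof}
Saturating a Higgs subsheaf of the bundle $(\gr M)/p$ does not decrease $c$. Saturated subsheaves of nonnegative degree form a bounded family \cite[Lem.\ 1.7.9]{HL10}. So $c$ attains its maximum on some Higgs subsheaf $\cG$. Since $\cG^\sharp\subset M/p$, the sheaf $\gr\cG^\sharp$ is again a Higgs subsheaf of $(\gr M)/p$. If $c(\cG)>0$, Lemma \ref{Cartier} gives $c(\gr\cG^\sharp)>c(\cG)$, a contradiction.
\end{proof}

\begin{theorem}\label{fixed}
If $D$ is weakly admissible and has a Higgs-semistable lattice, then it has a lattice fixed by $\Psi$.
\end{theorem}
\begin{proof}
We argue by induction on the rank.

\emph{Case 1: some proper nonzero $\cE'\subset\cE$ has $t_H(\cE')=t_N(\cE')$.}
Then $V'$ and $V''=V/V'$ are weakly admissible. By Lemma \ref{extension}(ii) and induction, they have fixed lattices $M'$ and $M''$. Form $N_a$ as in Lemma \ref{extension}(i), and choose $b$ such that the sequences there are exact for all $a\ge b$. Then $N_a^i=N_b^i+p^{-a}M'^{\,i}$, and so
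\[
\Psi(N_a)=\Psi(N_b)+p^{-a}M'.
\]
The lattices $\Psi(N_b)$ and $N_b$ both have image $M''$ in $V''$. Being coherent, they become equal after adding $p^{-a}M'$ for large $a$. Thus $\Psi(N_a)=N_a$.

\emph{Case 2: every proper nonzero $\cE'$ has $t_H(\cE')<t_N(\cE')$.}
Let $M$ be Higgs-semistable, and define
\[
L_0=M,\qquad L_{n+1}=M\cap\Psi(L_n).
\]
This is a decreasing sequence of Higgs-semistable lattices, by Lemmas \ref{compare} and \ref{Cartier}. It suffices to find $n$ such that one of $L_n$ and $\Psi(L_n)$ contains the other. Indeed, the quotient is then semistable, and it has length zero at $\xi$ by \eqref{index}, so it vanishes.

For each $a$, the images of the $L_n$ in $M/p^a$ are semistable, so they stabilize to a submodule $Q_a$. The maps $Q_{a+1}\to Q_a$ are surjective. On an affine formal open, $\varprojlim Q_a$ is thus a submodule of $M$ with image $Q_a$ for every $a$. It is the only such submodule, by Krull's intersection theorem. These submodules therefore glue to a $\nabla$-stable coherent submodule $L\subset M$. It is contained in every $L_n$, and for each $a$ we have
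\begin{equation}\label{limit}
L_n\subset L+p^aM\qquad\text{for }n\gg0.
\end{equation}

The Artin--Rees lemma, applied to the image of $M^i$ in $M/L$, gives $b$ such that $(L+p^aM)\cap M^i\subset L^i+p^{a-b}M^i$ for all $i$ and all $a\ge b$. For $n\gg0$ we get
\[
L\subset L_{n+1}\subset\Psi(L_n)\subset\Psi(L)+p^{a-b}\Psi(M).
\]
As $a$ is arbitrary, $L\subset\Psi(L)$. So the subconnection $L[1/p]$ is contained in the image under $\varphi$ of its Frobenius pullback, and the two agree because they have the same rank. Hence $L[1/p]$ is a sub-$F$-isocrystal. It satisfies $t_H\ge t_N$ by \eqref{index}, so it is $V$ or $0$.

If it is $V$, then $L\supset p^aM$ for some $a$, and \eqref{limit} gives $L_n=L\subset\Psi(L_n)$ for large $n$. If it is $0$, then \eqref{limit} gives $\Psi(L_n)\subset M$ for large $n$, so that $\Psi(L_n)=L_{n+1}\subset L_n$.
\end{proof}

After a Tate twist, Theorem \ref{A}(a) follows from Theorem \ref{FH}, Proposition \ref{necessary} and Theorem \ref{fixed}.

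\section{Period sheaves on the universal cover}
This section proves Theorem \ref{C}. The field $K$ and the prime $p$ are arbitrary, and filtrations are by subbundles.

\subsection{Constant period sheaves}
We work on the pro-\'etale site of $X_K$ \cite{Sch13}. Let $\tX\to X_K$ be the universal pro-finite-\'etale cover, with group $\pi$. Let $\pi^g\subset\pi$ be the geometric fundamental group.

We recall some facts from \cite[\S\S2.3--2.4]{GR24} and \cite[\S7]{Sch13}. There is an exact tensor functor $\cE\mapsto\BB_\crys(\cE)$ from $F$-isocrystals to vector bundles over $\BB_\crys$ with Frobenius. Its base change to $\BB_\dR$ is
\[
\MM=(V\otimes\cO\BB_\dR)^{\nabla=0},
\]
and a filtration on $V$ defines the $\BB_\dR^+$-lattice $\MM^+=\Fil^0(V\otimes\cO\BB_\dR)^{\nabla=0}$. The object $D$ is associated with a local system $L$ if there is a Frobenius equivariant isomorphism $\BB_\crys(\cE)\simeq L\otimes\BB_\crys$ that identifies $\MM^+$ with $L\otimes\BB_\dR^+$. Crystalline local systems are stable under tensor products and subquotients. The map $\BB_\crys\to\BB_\dR$ is injective, and $\BB_\crys^{\varphi=1}\cap\BB_\dR^+=\widehat\QQ_p$ \cite[\S6.2]{Bri08}.

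\begin{lemma}\label{cohomology}
Let $\BB$ be one of $\hO$, $\BB_\dR^+$, $\BB_\dR$, $\BB_\crys$, and let $B$ be the corresponding ring $C$, $B_\dR^+$, $B_\dR$, $B_\crys$. Then $H^0(\tX,\BB)=B$ and $H^1(\tX,\BB)=0$.
\end{lemma}
\begin{proof}
We have $H^0(\tX,\mathbb{F}_p)=\mathbb{F}_p$ and $H^1(\tX,\mathbb{F}_p)=0$. Apply the primitive comparison theorem \cite[Thm.\ 5.1]{Sch13} to the finite covers of $X_C$. It shows that $H^0(\tX,\cO^+/p)$ is almost $\cO_C/p$ and that $H^1(\tX,\cO^+/p)$ is almost zero. D\'evissage and passage to the limit give the first three cases.

The sheaf $\mathbb{A}_\crys/p$ is free over $\hO^{\flat+}/(p^\flat)^p$, on a basis of $A_\crys/p$ over $\cO_C^\flat/(p^\flat)^p$. So the same almost statement holds for each $\mathbb{A}_\crys/p^n$. An almost zero $A_{\inf}/p^n$-module is killed by $\mu=[\epsilon]-1$. The errors in the limit are thus killed by a power of $\mu$, and $\BB_\crys=\mathbb{A}_\crys[1/\mu]$.
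\end{proof}

We call a vector bundle over $\BB$ \emph{constant} if its restriction to $\tX$ is $P\otimes_B\BB$ for a finite projective $B$-module $P$. Then $P$ is its module of sections over $\tX$, and $\pi^g$ acts $B$-linearly on $P$. By Lemma \ref{cohomology}, extensions of constant bundles are constant.

\subsection{Higgs bundles}
Call a Higgs bundle on $X_K$ or $X_C$ \emph{numerically flat} if it is slope semistable and has vanishing rational Chern classes. If $V$ is a filtered connection, the condition on the Chern classes of $\gr V$ is automatic.

\begin{theorem}\label{Simpson}
\begin{enumerate}[label=\upshape{(\roman*)}]
\item A saturated Higgs subsheaf of degree zero of a numerically flat Higgs bundle is a numerically flat subbundle \cite[Thm.\ 2]{Sim92}. Hence the image of a map of numerically flat Higgs bundles is a numerically flat subbundle.
\item Every connection on $X_K$ has a Griffiths transverse filtration whose graded Higgs bundle is numerically flat. (See \cite{Sim10} for curves, and \cite[Thm.\ 5.5]{Lan14} with \cite[Thm.\ 2]{Sim92} in general.)
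\item On a smooth projective variety over $C$, a numerically trivial line bundle becomes a trivial $\hO$-module on the universal pro-finite-\'etale cover \cite{DW05,Heu24}.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{strict}
Assume that $\gr V$ is slope semistable, and let $V'\subset V$ be a subconnection. Then $\gr V'$ and $\gr(V/V')$ are numerically flat Higgs bundles. In particular, the induced filtration on $V'$ commutes with taking fibers.
\end{lemma}
\begin{proof}
The Higgs subsheaf $\gr V'\subset\gr V$ has the Hilbert polynomial of a trivial bundle. Its saturation has degree zero, so it has the same Hilbert polynomial by Theorem \ref{Simpson}(i). Thus $\gr V'$ is saturated, and Theorem \ref{Simpson}(i) applies to it.
\end{proof}

Let $\nu$ be the projection from the pro-\'etale site over $X_C$ to the \'etale site of $X_C$. The sheaf $\OC=\gr^0\cO\BB_\dR$ is locally a polynomial algebra over $\hO$, and it carries a Higgs field with kernel $\hO$. Moreover $R\nu_*\OC=\cO_{X_C}$ \cite[\S6]{Sch13}, \cite[\S2]{LZ17}. For an $\hO$-bundle $\cG$ on $X_C$, put $\cH(\cG)=\nu_*(\cG\otimes\OC)$.

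Let $\mathcal{C}$ be the class of $\cG$ such that $\cH(\cG)$ is a numerically flat Higgs bundle with nilpotent Higgs field, and $\cH(\cG)\otimes\OC\to\cG\otimes\OC$ is an isomorphism. This class is stable under direct summands. It is stable under extensions because $R^1\nu_*\OC=0$. Ignoring Tate twists, for a filtered connection $V$ we have
\begin{equation}\label{graded}
(\MM^+/t)\otimes\OC\simeq\gr V\otimes\OC,
\end{equation}
compatibly with Higgs fields \cite[Thm.\ 7.6]{Sch13}. So $\MM^+/t\in\mathcal{C}$ whenever $\gr V$ is slope semistable.

The following lemma is well known in the $p$-adic Simpson correspondence \cite{Fal05}.

\begin{lemma}\label{etale}
If $D$ is associated with a crystalline local system $L$, then $\gr V$ is slope semistable. In particular $L\otimes\hO\in\mathcal{C}$.
\end{lemma}
\begin{proof}
Suppose that a Higgs subsheaf of rank $r$ has determinant $N$ of positive degree. The Higgs field is nilpotent, so it kills the image of $N\to\wedge^r\gr V$. By \eqref{graded} we get a map $\nu^*N\to\wedge^rL\otimes\hO$, which is nowhere zero over a dense Zariski open subset.

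Restrict to a general complete intersection curve $Y$. Choose an effective divisor $Z\ne0$ on $Y$ with $\deg N|_Y(-Z)=0$. By Theorem \ref{Simpson}(iii) and Lemma \ref{cohomology} for $\hO$ on $Y$, the map $\nu^*N|_Y(-Z)\to\wedge^rL\otimes\hO$ is given on $\widetilde Y$ by a constant vector. That vector is nonzero and vanishes above $Z$, which is absurd.
\end{proof}

\subsection{Constancy}
We say that a $B_\dR$-representation of $\pi^g$ has \emph{crystalline constituents} if each irreducible subquotient occurs in $L\otimes B_\dR$ for some crystalline local system $L$. We may replace $L$ by its semisimplification, which is also semisimple under the normal subgroup $\pi^g$. Each constituent is then the base change of a direct summand of $L\otimes\overline\QQ_p$. The property is stable under subquotients, extensions and tensor products.

\begin{proposition}\label{lattice}
Let $\mathcal{P}$ be a constant $\BB_\dR$-bundle whose space of sections $P$ has crystalline constituents. Let $V$ be a filtered connection with $\gr V$ slope semistable, and assume that $\MM$ embeds into $\mathcal{P}$. Then there is a finitely generated $\pi^g$-stable $B_\dR^+$-submodule $P^+\subset P$ such that $\MM^+=P^+\otimes\BB_\dR^+$ on $\tX$.
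\end{proposition}
\begin{proof}
By quasi-compactness, $\MM^+\subset P_1\otimes\BB_\dR^+$ for some $B_\dR^+$-lattice $P_1\subset P$. For an affinoid perfectoid $U$ over $\tX$, the module $\BB_\dR^+(U)$ is $t$-complete and $t$-torsionfree. It is therefore the $t$-adic completion of a free $B_\dR^+$-module. Let $P^+\subset P_1$ be the span of the coordinates of all local sections of $\MM^+$. It is the smallest submodule with $\MM^+\subset P^+\otimes\BB_\dR^+$. Hence it is $\pi^g$-stable, and $P^+\otimes\BB_\dR^+$ descends to $X_C$.

Comparing characters shows that the irreducible subquotients of $\overline P=P^+/t$ are direct summands of $L\otimes C$ with $L$ crystalline. So the bundle on $X_C$ defined by $\overline P\otimes\hO$ lies in $\mathcal{C}$, by Lemma \ref{etale}. Consider the map
\[
f\colon\MM^+/t\longrightarrow\overline P\otimes\hO
\]
between objects of $\mathcal{C}$. By Theorem \ref{Simpson}(i), the image of $\cH(f)$ is a subbundle, say of rank $r$. Its determinant $N$ is numerically trivial and has zero Higgs field. We have $f\otimes\OC=\cH(f)\otimes\OC$, and $\OC$ locally retracts onto $\hO$. So $\im f$ is a subbundle of rank $r$. Taking kernels of the Higgs fields gives $\det\im f\simeq\nu^*N$.

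By Theorem \ref{Simpson}(iii) and Lemma \ref{cohomology}, $\det\im f$ is generated on $\tX$ by a vector of $\wedge^r\overline P$. Hence $\im f=\overline P'\otimes\hO$ for a subspace $\overline P'\subset\overline P$. The minimality of $P^+$ forces $\overline P'=\overline P$. So $f$ is surjective, and Nakayama's lemma finishes the proof.
\end{proof}

\begin{proposition}\label{constant}
If $\cE$ is of \'etale origin, then $\BB_\crys(\cE)$ is constant, and $H^0(\tX,\MM)$ has crystalline constituents.
\end{proposition}
\begin{proof}
The class of $F$-isocrystals with these two properties contains the admissible ones and the constant ones. It is stable under tensor products and extensions.

We claim that it is also stable under subquotients. Let $\cE$ be in the class, with $\BB_\crys(\cE)=P\otimes\BB_\crys$ on $\tX$, and let $\cE'\subset\cE$. Filter the connection of $\cE'$ as in Theorem \ref{Simpson}(ii). Proposition \ref{lattice} shows that $\BB_\crys(\cE')\otimes\BB_\dR$ is a constant subbundle of $P\otimes\BB_\dR$. Let $P'\subset P$ be the fiber of $\BB_\crys(\cE')$ at one $C$-point of $\tX$; it is a direct summand. The map
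\[
\BB_\crys(\cE')\longrightarrow(P/P')\otimes\BB_\crys
\]
vanishes after base change to $\BB_\dR$, so it vanishes. Thus $\BB_\crys(\cE')\subset P'\otimes\BB_\crys$. These are subbundles of the same rank, so they are equal. This proves the claim for $\cE'$ and for $\cE/\cE'$.

It remains to treat an irreducible $F$-isocrystal $\cE$ of \'etale origin. The isocrystal underlying an irreducible $F$-isocrystal is semisimple, since its socle is stable under Frobenius. So an admissible $F$-isocrystal has an irreducible subquotient $\mathcal{A}$ for which the space $Q$ of maps of isocrystals $\mathcal{A}\to\cE$ is nonzero. Now $Q$ is an $F$-isocrystal over $k$, and $\cE$ is a quotient of $\mathcal{A}\otimes Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The conditions are necessary by Lemma \ref{etale}. Assume that they hold. By Propositions \ref{constant} and \ref{lattice}, on $\tX$ we have
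\[
\BB_\crys(\cE)=P\otimes\BB_\crys,\qquad\MM^+=P^+\otimes\BB_\dR^+,
\]
where $P^+$ is a lattice in $P_\dR=P\otimes B_\dR$. Fix a classical point $x$ and a $C$-point of $\tX$ above it. Taking fibers identifies $P$ with $D_x\otimes B_\crys$, and $P^+$ with $\Fil^0(V_x\otimes B_\dR)$.

\emph{Step 1: $D_x$ is weakly admissible.}
Weak admissibility of $D$ is preserved by finite Galois extension of $K$, because the maximal destabilizing sub-$F$-isocrystal is unique and so descends. In this step we may therefore assume that $x$ is $K$-rational.

Suppose that $D_x$ is not weakly admissible. Let $Q\subset D_x$ be its maximal destabilizing subobject, of rank $r$, so that $t_H(Q)>t_N(Q)$. The pair $(P^{\varphi=1},P^+)$ is the vector bundle on the Fargues--Fontaine curve attached to $D_x$. Its Harder--Narasimhan filtration comes from that of $D_x$ \cite[\S10.5]{FF18}. The group $\pi^g$ acts on this bundle, so it preserves the line
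\[
\ell=\det Q\otimes B_\dR\subset\wedge^rP_\dR.
\]

Since $\wedge^rP_\dR$ has crystalline constituents, $\ell$ is the image of a $\pi^g$-equivariant map $h\colon L\otimes B_\dR\to\wedge^rP_\dR$, with $L$ crystalline and semisimple. Let $\mathcal{A}$ be the isocrystal of $L$. By the comparison theorems \cite[Thm.\ 7.11]{Sch13} and \cite{Ogu84} in degree zero, $h$ is the fiber at $x$ of an element of
\[
\Hom_{\mathrm{Isoc}}(\mathcal{A},\wedge^r\cE)\otimes B_\dR.
\]
So $\ell$ is stable under the Tannakian group of isocrystals at $x$, and hence so is $Q$. Therefore $Q$ is the fiber of a subisocrystal $\cE'\subset\cE$. It is stable under Frobenius because its fiber is. Lemma \ref{strict} gives
\[
t_H(\cE')=t_H(Q)>t_N(Q)=t_N(\cE'),
\]
contradicting the weak admissibility of $D$.

\emph{Step 2: the local system.}
By the Colmez--Fontaine theorem for $D_x$, the $\QQ_p$-vector space $T=P^{\varphi=1}\cap P^+$ satisfies $T\otimes B_\crys=P$ and $T\otimes B_\dR^+=P^+$. Consider the pro-\'etale sheaf
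\[
L=\BB_\crys(\cE)^{\varphi=1}\cap\MM^+
\]
on $X_K$. Its restriction to $\tX$ is $T\otimes(\BB_\crys^{\varphi=1}\cap\BB_\dR^+)=T\otimes\widehat\QQ_p$. So $L$ is given by a continuous representation of the profinite group $\pi$, and it has a $\ZZ_p$-lattice. The maps $L\otimes\BB_\crys\to\BB_\crys(\cE)$ and $L\otimes\BB_\dR^+\to\MM^+$ are isomorphisms on $\tX$, hence on $X_K$. Thus $D$ is associated with $L$.
\end{proof}

\section{Arbitrary weights}
We now combine the two previous sections to finish the proof of Theorem \ref{A}. Assume again that $p>2$ and $\cO_K=W$. Frobenius pullback permutes the isomorphism classes of irreducible subquotients of $(V,\nabla)$.

\begin{lemma}\label{auxiliary}
Let $V_1,\dots,V_f$ be one orbit of this permutation, and give each $V_i$ any Griffiths transverse filtration. For some $b\ge1$, the filtered connection $(V_1\oplus\dots\oplus V_f)^{\oplus b}$ has a weakly admissible Frobenius structure.
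\end{lemma}
\begin{proof}
Choose isomorphisms $\Fr^*V_i\simeq V_{i+1}$ for $i\in\ZZ/f$. They make $S=\bigoplus_iV_i$ an irreducible $F$-isocrystal. Write
\[
\frac{t_H(S)-t_N(S)}{\rk S}=\frac ab,\qquad b\ge1.
\]
Let $Q$ be the constant $F$-isocrystal with basis $e_1,\dots,e_b$, where $\varphi e_j=e_{j+1}$ for $j<b$ and $\varphi e_b=p^ae_1$. Give it the trivial filtration. We show that $S\otimes Q$ is weakly admissible.

Take an irreducible sub-$F^b$-isocrystal of $S$. Its Frobenius translates are irreducible, have the same average slope, and span $S$. So all irreducible $F^b$-subquotients of $S$ have the average slope of $S$. Since $\varphi^be_j=p^ae_j$, those of $S\otimes Q$ have average slope $t_H(S)/\rk S$.

Now let $S'\subset S\otimes Q$ be a sub-$F$-isocrystal. As a connection, $S'=\bigoplus_iS_i'$ with $S_i'\subset V_i^{\oplus b}$ isomorphic to $V_i^{\oplus m}$, where $m$ does not depend on $i$. By the last paragraph, $t_N(S')=m\,t_H(S)$. Some coordinate projection $V_i^{\oplus b}\to V_i^{\oplus m}$ is an isomorphism on $S_i'$. It respects the filtrations, so $t_H(S_i')\le m\,t_H(V_i)$. Hence $t_H(S')\le t_N(S')$, with equality for $S'=S\otimes Q$.
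\end{proof}

\begin{proof}[Proof of Theorem \ref{A}(b)]
Consider a filtration with torsionfree graded pieces on an irreducible connection of rank less than $p$. If $\gr^j=0$, then $\Fil^j=\Fil^{j+1}$ is $\nabla$-stable. So the jumps are consecutive, and after a shift they lie in $[0,p-2]$.

Suppose that $D$ is weakly admissible and has a Higgs-semistable lattice $M$. By Lemma \ref{extension}(ii), every irreducible subquotient of $V$ has a Higgs-semistable lattice for its induced filtration. Its graded pieces are then torsionfree, so we may shift the jumps into $[0,p-2]$. With these filtrations, the objects given by Lemma \ref{auxiliary} are admissible, by Theorems \ref{fixed} and \ref{FH}(i). Hence $\cE$ is of \'etale origin.

If $\cG\subset\gr V$ is a Higgs subsheaf, then $(\cG\cap\gr M)/p$ is a Higgs subsheaf of $(\gr M)/p$ of the same degree. So $\gr V$ is slope semistable, and $D$ is admissible by Theorem \ref{C}.

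Conversely, suppose that $D$ is admissible, and choose a composition series of $(V,\nabla)$. By Lemmas \ref{etale} and \ref{strict}, each factor has numerically flat graded Higgs bundle for the induced filtration. Shift these filtrations into $[0,p-2]$. Complete a given factor to an orbit by using other factors. The object given by Lemma \ref{auxiliary} is of \'etale origin, so it is admissible by Theorem \ref{C}. By case (a) it has a Higgs-semistable lattice. Lemma \ref{extension}(ii) now shows that each factor has one, and then that $V$ has one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
By Theorem \ref{Simpson}(i), over a finite extension of the number field $\gr V$ is a successive extension of geometrically slope stable Higgs bundles with vanishing Chern classes. Spread out $Y$, the filtered connection and these extensions. Geometric slope stability is an open condition, so the factors stay slope stable at almost all places.

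A slope stable Higgs bundle with $c=0$ is semistable in our sense. Indeed, nonzero Higgs subsheaves of smaller rank have negative degree, and those of full rank have torsion quotient. So at almost all places the spread-out lattice is Higgs-semistable, by Lemma \ref{abelian}(i). After discarding the ramified places and the small primes, Theorem \ref{A}(a) applies.
\end{proof}

\section{Rank two}
This section makes Theorem \ref{A} explicit in rank two and proves Theorem \ref{D}. Let $p>2$, and let $X$ be a smooth projective curve over $W$.

\subsection{The mass formula}
Let $G$ be a $p$-divisible group on $X_k$ of height two and dimension one. Let $\cE$ be its Dieudonn\'e $F$-isocrystal, $M$ the value of its Dieudonn\'e crystal on $X$, and $\omega\subset M/p$ its Hodge bundle. We assume that $G$ has both ordinary and supersingular fibers, and that its Kodaira--Spencer map is nonzero. The Hasse invariant then cuts out a nonzero divisor $\Sigma$, with $\deg\Sigma=(p-1)\deg\omega$.

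\begin{proposition}\label{mass}
Let $N\subset V$ be a line subbundle, and let $D$ be $\cE$ with the filtration $\Fil^0=V$, $\Fil^1=N$, $\Fil^2=0$. Then $(p-1)\deg N\le\deg\Sigma$, and equality holds if and only if $D$ is admissible.
\end{proposition}
\begin{proof}
A $\nabla$-stable line subbundle of $M/p$ differs from $\omega$. So it injects into $(M/p)/\omega$ and has negative degree. This has two consequences. First, $V$ is irreducible, so $D$ is weakly admissible. Second, a $\nabla$-semistable lattice contained in $M$ but not in $pM$ surjects onto $M/p$, so it equals $M$. By Theorem \ref{A} and Lemma \ref{compare}(ii), $D$ is therefore admissible if and only if $M$ is Higgs-semistable.

The subsheaf $\overline N=(M\cap N)/p$ of $M/p$ has the same degree as $N$. If this degree is nonnegative, then $\overline N\subset\omega$. This proves the inequality, and shows that equality holds exactly when $\overline N=\omega$. In that case $(\gr M)/p$ is stable, since the Kodaira--Spencer map is nonzero.

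Conversely, assume that $(\gr M)/p$ is semistable. Its Higgs subsheaf $(M/p)/\overline N$ is then torsionfree of degree $\le0$. So $\overline N$ is saturated and contained in $\omega$, which means that $\overline N=\omega$.
\end{proof}

\subsection{Regluing a Shimura curve}
\begin{proof}[Proof of Theorem \ref{D}]
Take an indefinite quaternion division algebra over $\QQ$ that is split at $p$, and a sufficiently small level prime to $p$. For a large enough finite field $k$, a component $Y$ of the Shimura curve is smooth and projective over $W$, of genus $g\ge3$ \cite{Buz97}. The $p$-divisible group of the universal abelian surface is $G^2$, where $G$ has height two and dimension one. By Serre--Tate theory, the Kodaira--Spencer map of $G$ is an isomorphism. So $\deg\omega=g-1$, and $G_k$ satisfies the assumptions above. We may assume that there is a supersingular point $s\in Y(k)$.

Let $(M_Y,\Fil^1)$ be the filtered Dieudonn\'e module of $G$ on the formal completion of $Y$. Let $U_0$ be the formal open complement of $s$. Choose an affine formal neighborhood $U_1$ of $s$, an \'etale coordinate $u$ on $U_1$ whose reduction vanishes only at $s$, and a basis $e_1,e_2$ of $M_Y|_{U_1}$ with $e_1$ generating $\Fil^1$. Put $U_{01}=U_0\cap U_1$.

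An automorphism $\psi$ of $U_{01}$ that is the identity modulo $p$ gives a Taylor isomorphism $\varepsilon_\psi\colon\psi^*M_Y\to M_Y$. We claim that $\psi$ can be chosen so that
\[
\varepsilon_\psi(\psi^*\Fil^1)=\cO\cdot\Bigl(e_1+\frac pu\,e_2\Bigr).
\]
The identity works modulo $p$. Suppose that $\psi$ works modulo $p^n$. Since $p>2$, replacing $\psi^*u$ by $\psi^*u+p^nh$ changes $\varepsilon_\psi(\psi^*e_1)$ by $p^nh\nabla_{\partial_u}e_1$ modulo $p^{n+1}$. The section $\nabla_{\partial_u}e_1$ generates $M_Y/\Fil^1$, so some $h$ gives a solution modulo $p^{n+1}$. The claim follows in the limit.

Glue $U_1$ to $U_0$ along $\psi$. The result is a smooth proper formal curve lifting $Y_k$, so it is the completion of a smooth projective curve $X$ over $W$. The value $M$ of the Dieudonn\'e crystal of $G_k$ on $X$ is obtained by gluing along $\varepsilon_\psi$. Hence the submodules
\[
\Fil^1\ \text{on }U_0\qquad\text{and}\qquad\cO\cdot(ue_1+pe_2)\ \text{on }U_1
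\]
glue to an invertible subsheaf of $M$ with reduction $\omega(-s)$. The section $ue_1+pe_2$ has no zero on the generic fiber. So we obtain a line subbundle $N\subset V=M[1/p]$ of degree $g-2$. Let $D$ be the corresponding filtered $F$-isocrystal.

At a classical point that does not specialize to $s$, the fiber of $D$ comes from a $p$-divisible group, so it is weakly admissible. At a point that specializes to $s$, the fiber has slopes $1/2$ and thus no subobject of rank one. It has $t_H=t_N=1$, so it is also weakly admissible.

Since $\deg N=g-2>0$, the line $N$ is not $\nabla$-stable. So the only Higgs line subbundle of $\gr V$ is $V/N$, which has negative degree, and $\gr V$ is stable. Finally $\deg N<\deg\omega$, so $D$ is not admissible by Proposition \ref{mass}.
\end{proof}

The same $F$-isocrystal underlies an admissible object on $Y$. By Theorem \ref{C}, it is not of \'etale origin with respect to $X$. So that property depends on the lift of the special fiber.

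\end{document}
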